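\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\one}{\mathbf 1}

\title[Poisson distribution for primes in ideal classes]
{Poisson distribution for primes in ideal classes and the least prime represented by a binary quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
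We study the small primes represented by positive definite binary quadratic forms of large discriminant $D$. We prove unconditionally that, for almost all $D$, the primes represented by a random class form a Poisson process on the scale $\frac12h(D)\log|D|$. In particular, the least prime in an ideal class is exponentially distributed on this scale. Previously its order of magnitude was known for almost all classes only under the generalized Riemann hypothesis together with a pair correlation conjecture. The proof combines an average of singular series, in the manner of Freiberg, Kurlberg and Rosenzweig, with linear equations in primes and the action of small ideals on the class group.
\end{abstract}

\maketitle

\section{Introduction}

Every primitive, positive definite binary quadratic form represents infinitely many primes, but the first of them may be large or small. The form $x_1^2+nx_2^2$ represents no prime below $n$, while the first coefficient of a reduced form of discriminant $D$ is at most $\sqrt{|D|/3}$ and may itself be prime. For a typical form there is a simple prediction. The primes in question come from prime ideals of a quadratic order, and about $x/\log x$ of these have norm at most $x$. If they fell into the $h(D)$ classes independently at random, each class would receive its first few primes according to a Poisson process, with mean spacing about $h(D)\log h(D)$.

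To make this precise, let $D$ be a negative discriminant, that is, a negative integer congruent to $0$ or $1$ modulo $4$. Let $\mathcal O_D$ be the order of discriminant $D$, let $\Cl(D)$ be its group of invertible ideal classes, and let $h(D)=\#\Cl(D)$. A class $C$ has a norm form $Q_C$, which is a primitive positive form of discriminant $D$, determined up to $\mathrm{GL}_2(\Z)$. Let $p(C)$ be the least prime represented by $Q_C$. Put
\begin{equation}
 T_D=\tfrac12h(D)\log|D|,
\end{equation}
and for an interval $I\subseteq(0,\infty)$ put
\begin{equation}
 \nu_C(I)=\tfrac12\#\{v\in\Z^2: Q_C(v)\text{ is prime and }Q_C(v)/T_D\in I\}.
\end{equation}
If $D<-4$ is fundamental, then $\nu_C(I)$ is the number of prime ideals of degree one in $C$ whose norm lies in $T_DI$.

By a \emph{pattern} $E$ we mean a list of disjoint bounded intervals $I_1,\dots,I_r\subseteq(0,\infty)$, together with integers $n_1,\dots,n_r\ge0$. The class $C$ \emph{has pattern} $E$ if $\nu_C(I_j)=n_j$ for every $j$. For a Poisson process of unit intensity the corresponding event has probability
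\[
 \varpi(E)=\prod_{j=1}^r e^{-|I_j|}\frac{|I_j|^{n_j}}{n_j!}.
\]
Our main result confirms the prediction for almost every discriminant, with no unproved hypothesis.

\begin{theorem}\label{thm:main}
There is a set $\mathcal D$, of relative density one among the negative discriminants, for which the following hold as $D\to-\infty$ through $\mathcal D$.

\textup{(a)} For every fixed $\lambda>0$,
\[
 \frac1{h(D)}\#\{C\in\Cl(D):p(C)\le\lambda T_D\}\to1-e^{-\lambda}.
\]

\textup{(b)} For every fixed pattern $E$,
\[
 \frac1{h(D)}\#\{C\in\Cl(D):C\text{ has pattern }E\}\to\varpi(E).
\]
\end{theorem}

Part (b) says that the rescaled gaps between the successive primes of a random class tend to independent exponential variables. Fundamental discriminants have positive density, so the theorem applies to almost all imaginary quadratic fields.

The patterns are also asymptotically independent of the group structure.

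\begin{theorem}\label{thm:group}
The set $\mathcal D$ can be chosen so that the following also hold as $D\to-\infty$ through $\mathcal D$.

\textup{(a)} Fix patterns $E_1,\dots,E_s$ and distinct squarefree integers $m_1,\dots,m_s\ge1$. Suppose that each $m_i$ is prime to $D$ and is the norm of an ideal $\fa_i$ of $\mathcal O_D$. Then the proportion of classes $C$ such that $C\fa_i$ has pattern $E_i$ for every $i$ is $\varpi(E_1)\cdots\varpi(E_s)+o(1)$.

\textup{(b)} Fix a pattern $E$. Uniformly over the nontrivial characters $\xi$ of $\Cl(D)$,
\[
 \sum_{C\text{ has pattern }E}\xi(C)=o(h(D)).
\]
In particular, Theorem \ref{thm:main} holds within every coset of every subgroup of bounded index.
\end{theorem}

This has a consequence for every class, with no exceptions.

\begin{corollary}\label{cor:prod}
Fix $\lambda>0$, and let $D\in\mathcal D$ be large in terms of $\lambda$. Then every class in $\Cl(D)$ contains a product of three prime ideals, each of norm at most $\lambda T_D$. If $\lambda>\log2$, then two such ideals suffice.
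\end{corollary}

As in the work of Gallagher \cite{Gal} and of Freiberg, Kurlberg and Rosenzweig \cite{FKR}, the Poisson law comes from the mean value of a singular series. For $z\ge1$ write
\[
 P(z)=\prod_{p\le z}p,\qquad L_z(D)=\prod_{p\le z}\Big(1-\frac{\chi_D(p)}p\Big)^{-1},
\]
where $\chi_D$ is the Kronecker symbol. Let $Q_0$ be a primitive positive form of discriminant $D_0$. For $i=1,\dots,k$, let $\Gamma_i\subseteq\Z^2$ be a lattice of index $m_i\mid P(z)$ on which $Q_0/m_i$ is a primitive integral form. (The basic example is $\Gamma_i=\Z^2$.) Let $\bv=(v_1,\dots,v_k)$, where the $v_i\in\Gamma_i$ are pairwise nonparallel and primitive in $\Z^2$. Define
\begin{equation}\label{eq:delta}
 \delta_{\bv}(p)=
 \begin{cases}
  \prod_{i\le k}\one\{p\nmid Q_0(v_i)/m_i\},& p\le z,\\[2pt]
  p^{-3}\#\{Q\bmod p: p\nmid Q(v_1)\cdots Q(v_k)\},& p>z,
 \end{cases}
\end{equation}
where $Q$ runs over all binary quadratic forms modulo $p$, and let
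\[
 \fS(\bv)=\prod_p\frac{\delta_{\bv}(p)}{(1-1/p)^k}.
\]
The product converges by Lemma \ref{lem:eps}. Finally, let $\mathcal H$ be the half plane $\{x_2>0\}\cup\{x_2=0,\ x_1>0\}$. Distinct primitive vectors in $\mathcal H$ are nonparallel.

\begin{proposition}\label{prop:ss}
Fix $k\ge1$, $z\ge2$, and $Q_0,\Gamma_1,\dots,\Gamma_k$ as above. Fix Jordan measurable sets $\mathcal A_1,\dots,\mathcal A_k\subseteq\mathcal H$ within distance $R$ of the origin. As $y\to\infty$,
\[
 \sideset{}{^*}\sum_{v_i\in\Gamma_i\cap y\mathcal A_i}\fS(\bv)
 =y^{2k}\bigg(\prod_{i=1}^k\frac{\area(\mathcal A_i)}{m_iL_z(D_0)}
 +O_k\Big(\frac{R^{2k}(\log z)^k}{z}\Big)+o(1)\bigg),
\]
where the star restricts the sum to tuples of distinct primitive vectors.
\end{proposition}

\section{Discussion}

The analog of Linnik's theorem for ideal classes, $p(C)\le|D|^{O(1)}$, goes back to Fogels \cite{Fog} and Weiss \cite{Wei}; see \cite{TZ} for an explicit exponent. Ditchen \cite{Dit} obtained $p(C)\le|D|^{3+\varepsilon}$ for most classes of most fundamental discriminants. The closest earlier results known to us are due to Sardari. In \cite{Sar1} he showed that the generalized Riemann hypothesis gives $p(C)\le h(D)(\log|D|)^{2+\varepsilon}$ for all but $o(h(D))$ classes, and that one logarithm can be removed by assuming in addition a form of the pair correlation conjecture. In \cite{Sar2} he proved unconditionally that a positive proportion of classes represent a prime of size $O(h(D)\log|D|)$, provided that a positive proportion of the primes of that size split. For almost all $D$, Theorem \ref{thm:main} replaces the positive proportion by almost all classes, and it identifies the limit law.

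Poisson laws for primes are usually conditional. Gallagher's theorem for short intervals \cite{Gal} and Leung's theorem for residue classes to a large modulus \cite{Leu} both assume versions of the prime tuples conjecture. Kravitz, Woo and Xu \cite{KWX} obtained an unconditional Poisson law for prime values of random polynomials, by averaging over the coefficients. We use the same observation: for fixed vectors $v_i$, the numbers $Q(v_i)$ are linear in the coefficients of $Q$. The vectors that matter here have length about $\sqrt{\log|D|}$. Bienvenu's uniform version \cite{Bie} of the Green--Tao--Ziegler theorem \cite{GT1,GT2,GTZ} can therefore take the place of a tuples conjecture.

Our treatment of the singular series follows \cite[Section 6]{FKR}, whose method in turn descends from \cite{KR,GK}. Small primes are handled by an exact identity over complete residue systems. The remaining factor is expanded as $\sum_d\epsilon_{\bv}(d)$, each term is bounded by means of the greatest common divisor of $d$ with a determinant, and lattice point counting shows that the terms with $d>1$ are small on average. Inclusion--exclusion then turns moments into probabilities. In our setting the mean of the local factor is $1-\chi_D(p)/p$ for each vector, rather than $1$. The resulting Euler product is cancelled by the class number in $T_D$.

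These ingredients give a Poisson law when all discriminants are pooled. To reach a single discriminant, one would normally bound a variance. That requires counting primes over pairs of forms with $b^2-4ac=b'^2-4a'c'$, and theorems on linear equations do not apply to this quadric. We use instead the fact, basic to Linnik's ergodic method \cite{Lin}, that an ideal of small norm acts on forms by a linear substitution with small coefficients. The action preserves $D$ and permutes $\Cl(D)$. By Cauchy--Schwarz, it is then enough to show that the primes in $C\fq$ and in $C\fq'$ are independent, for ideals $\fq,\fq'$ of distinct fixed prime norms. This is again a linear problem. The step resembles the van der Corput inequality and K\'atai's orthogonality criterion \cite{Kat}.

\subsection{Limitations}
We expect Theorem \ref{thm:main} to hold along all negative discriminants, but we do not prove this. We also obtain no rate of convergence. In particular, the argument says nothing about a family of density zero, such as the prime discriminants.

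\section{Notation}

We identify the form $Q(x_1,x_2)=ax_1^2+bx_1x_2+cx_2^2$ with the point $(a,b,c)$. The letters $p$ and $q$ denote primes, $D$ denotes a negative discriminant, and $\omega(d)$ is the number of prime factors of $d$. We write $\E_C$ for the average over $\Cl(D)$, and $(Z)_k=Z(Z-1)\cdots(Z-k+1)$. For a pattern $E$ we put
\[
 \varphi_E(C)=\one\{C\text{ has pattern }E\}-\varpi(E),
\]
so that $|\varphi_E|\le1$. If $\beta^2\equiv D\bmod4m$, we write
\[
 \fa(m,\beta)=\Z m+\Z\frac{\beta+\sqrt D}2.
\]
Let $V(z)=\prod_{p\le z}(1-1/p)$. By Mertens' theorem, each of $V(z)^{-1}$, $L_z(D)$ and $L_z(D)^{-1}$ is $O(\log z)$ for $z\ge2$.

A term $o(1)$ tends to zero as $X$, $N$ or $y$ tends to infinity with all other parameters fixed. Its rate may depend on those parameters, including $z$.

\section{Deducing the theorems from Proposition \ref{prop:ss}}

Besides Proposition \ref{prop:ss}, this section uses the three known results collected in Section \ref{sec:prelim}. We first average over $D$ and $C$ together.

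\begin{lemma}\label{lem:pooled}
Fix integers $s,M\ge1$ and $\Delta$, and patterns $E_1,\dots,E_s$. Fix distinct squarefree integers $m_1,\dots,m_s\ge1$ with $4m_i\mid M$ and $(m_i,\Delta)=1$, and integers $\beta_i$ with $\beta_i^2\equiv\Delta\bmod4m_i$. For $D\equiv\Delta\bmod M$ put
\[
 \Phi(C)=\prod_{i=1}^s\varphi_{E_i}\big(C\,\fa(m_i,\beta_i)\big).
\]
Then
\[
 \sum_{\substack{|D|\le X\\ D\equiv\Delta\bmod M}}\ \sum_{C\in\Cl(D)}\Phi(C)=o(X^{3/2}).
\]
\end{lemma}

\begin{proof}
Write $X=N^2$, $y=\sqrt{\log N}$ and $\fa_i=\fa(m_i,\beta_i)$. Let $E_i$ consist of the intervals $I_{ij}$ and the integers $n_{ij}$. Fix $0<\eta<1/20$. We shall bound the sum by $O(\eta N^3)$ for large $N$. Constants in $O(\eta)$ terms depend only on the data of the lemma.

\emph{Step 1: cells.}
Classes correspond to primitive reduced forms. Among the reduced forms with $|D|\le N^2$, only $O(\eta N^3)$ have $a\le\eta N$, since each $a$ allows $O(a)$ values of $b$ and $O(N^2/a)$ values of $c$. Let
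\[
 \mathcal R=\{(a,b,c)\in\R^3:|b|<a<c,\ 4ac-b^2<1\}.
\]
The part of $\mathcal R$ with $a>\eta$ is bounded and Jordan measurable. We may therefore choose finitely many disjoint boxes $\mathcal K$, with compact closures in $\mathcal R$, such that the dilates $N\mathcal K$ contain all but $O(\eta N^3)$ of the reduced forms with $|D|\le N^2$. After subdividing, we may assume that each box contains a real form $Q^*$ with
\begin{equation}\label{eq:osc}
 (1-\eta)Q^*(u)\le Q(u)\le(1+\eta)Q^*(u)\qquad(Q\in\mathcal K,\ u\in\R^2).
\end{equation}

Let $z\ge M$ be a large number, to be chosen later, and let $W=8MP(z)$. Consider the residue classes of forms modulo $W$ that contain a primitive positive form of discriminant congruent to $\Delta$ modulo $M$. Choose such a form $Q_0$ in each of them. A \emph{cell} is a set
\[
 \{Q\in N\mathcal K\cap\Z^3:Q\equiv Q_0\bmod W\}.
\]
The cells are disjoint, their number does not depend on $N$, and they contain every primitive form in the boxes $N\mathcal K$ with $D\equiv\Delta\bmod M$.

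Fix a cell. The number $L_z=L_z(D)$ is constant on it. Let $\Gamma_i$ be the lattice attached by Lemma \ref{lem:ideal} to $Q_0$, $m_i$ and $\beta_i$. It satisfies the hypotheses of Proposition \ref{prop:ss}, and every primitive form in the cell gives the same lattice. For all $Q$ in the cell and $v\in\Gamma_i$, the number $Q(v)/m_i$ is an integer congruent to $Q_0(v)/m_i$ modulo $P(z)$.

Let $-\sigma^2$ be the discriminant of $Q^*$, with $\sigma>0$. For a bounded interval $I$ put
\[
 \rho(u)=\frac{\pi Q^*(u)}{\sigma L_z},\qquad
 \mathcal A_i(I)=\{u\in\mathcal H:\rho(u)/m_i\in I\}.
\]
The ellipse $Q^*\le t$ has area $2\pi t/\sigma$, so
\begin{equation}\label{eq:area}
 \area\mathcal A_i(I)=m_iL_z|I|.
\end{equation}
This set lies within distance $O(\sqrt{\log z})$ of the origin, with a constant independent of $z$ and $Q_0$. For $Q$ uniformly distributed in the cell, define the random variables
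\[
 Z_i(I)=\#\{v\in\Gamma_i\cap y\mathcal A_i(I):Q(v)/m_i\text{ is prime}\},\qquad Z_{ij}=Z_i(I_{ij}).
\]

\emph{Step 2: moments.}
We claim that, for integers $k_{ij}\ge0$ with sum $k$, where $1\le k\le z$,
\begin{equation}\label{eq:mom}
 \E\prod_{i,j}(Z_{ij})_{k_{ij}}
 =\prod_{i,j}|I_{ij}|^{k_{ij}}+O\Big(\frac{(\log z)^{2k}}z\Big)+o(1),
\end{equation}
with an implied constant independent of $z$ and of the cell.

For nonzero $v\in\Gamma_i$ we have $Q(v)\gg N$. Suppose that $N$ is large and $Q(v)/m_i$ is prime. This prime exceeds $z$, so $Q(v)$ is squarefree and $v$ is primitive. Also $(Q_0(v),P(z))=m_i$. Since the $m_i$ are distinct, and the intervals belonging to a given $i$ are disjoint, no vector is counted by two of the $Z_{ij}$.

It follows that the product in \eqref{eq:mom} counts tuples $\bv=(v_1,\dots,v_k)$ of distinct primitive vectors. Here $k_{ij}$ specified entries lie in $\Gamma_i\cap y\mathcal A_i(I_{ij})$, and each entry gives a prime. Write $m^{(l)}$ for the index $m_i$ that belongs to $v_l$.

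Fix such a tuple, and write $Q=Q_0+Wt$, where $t$ is an integral form in the box $(N\mathcal K-Q_0)/W$. The functions
\[
 \psi_l(t)=\frac{Q_0(v_l)+W\,t(v_l)}{m^{(l)}}\qquad(l=1,\dots,k)
\]
are affine-linear in the three coefficients of $t$. They have integer coefficients of size $O_z(\log N)$. Their linear parts are pairwise independent, because the $v_l$ are nonparallel. They are positive on the box, with $\log\psi_l=(1+o(1))\log N$.

For $p\le z$, each $\psi_l$ is constant modulo $p$. For $p>z$, the form $Q_0+Wt$ runs over all forms modulo $p$. The local densities of the system are thus the numbers $\delta_{\bv}(p)$ in \eqref{eq:delta}.

If $\delta_{\bv}(p)=0$ for some $p\le z$, then one of the $\psi_l$ is never prime, and $\fS(\bv)=0$. Otherwise all local densities are positive, since $\delta_{\bv}(p)\ge1-k/p$ for $p>z$, and Theorem \ref{thm:lin} applies. Proper prime powers affect only $N^{5/2+o(1)}$ values of $t$. In either case, the probability that all the $\psi_l(t)$ are prime is
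\[
 (1+o(1))\frac{\fS(\bv)}{(\log N)^k}+O(N^{-1/3}),
\]
uniformly in $\bv$. There are $(\log N)^{O(1)}$ tuples. Summing over them by Proposition \ref{prop:ss}, and using \eqref{eq:area} and $y^2=\log N$, we get \eqref{eq:mom}. The same argument shows, for any fixed bounded interval $I$, that
\begin{equation}\label{eq:first}
 \E Z_i(I)=|I|+O\big((\log z)^2/z\big)+o(1).
\end{equation}

\emph{Step 3: inclusion--exclusion.}
Let $\alpha$ run over any subset of the pairs $(i,j)$, and put
\[
 S_J=\sum_{\substack{l_\alpha\ge0\\ \sum l_\alpha\le J}}(-1)^{\sum l_\alpha}
 \prod_\alpha\frac{(Z_\alpha)_{n_\alpha+l_\alpha}}{n_\alpha!\,l_\alpha!}.
\]
This vanishes unless $Z_\alpha\ge n_\alpha$ for all $\alpha$. In that case Vandermonde's identity gives
\[
 S_J=\prod_\alpha\binom{Z_\alpha}{n_\alpha}\sum_{l\le J}(-1)^l\binom{\sum_\alpha(Z_\alpha-n_\alpha)}{l}.
\]
Hence $S_{2J+1}\le\one\{Z_\alpha=n_\alpha\text{ for all }\alpha\}\le S_{2J}$.

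By \eqref{eq:mom}, the main term of $\E S_J$ is a truncation of the power series for $\prod_\alpha e^{-|I_\alpha|}|I_\alpha|^{n_\alpha}/n_\alpha!$. Choose $J$, then $z$, and then $N$ sufficiently large. We find that the probability that $Z_\alpha=n_\alpha$ for all $\alpha$ is within $\eta$ of this product, in every cell. Expanding the product over $i$ below, we conclude that
\begin{equation}\label{eq:frozen}
 \E\prod_{i=1}^s\Big(\one\{Z_{ij}=n_{ij}\text{ for all }j\}-\varpi(E_i)\Big)=O(\eta).
\end{equation}

\emph{Step 4: comparison with $\nu$.}
Call a form in a cell \emph{good} if it is primitive and $|L(1,\chi_D)/L_z-1|\le\eta$. An imprimitive form in a cell is divisible by a prime $p>z$. The number of these in all cells together is $\ll_\eta\sum_{p>z}(N/p)^3$. By this and Lemma \ref{lem:L} (a) and (b), we may take $z$ so large that only $O(\eta N^3)$ forms in the cells fail to be good.

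Let $Q$ be good, with class $C$. By Lemma \ref{lem:ideal},
\[
 \nu_{C\fa_i}(I)=\#\{v\in\Gamma_i\cap\mathcal H:Q(v)/m_i\text{ is prime and }Q(v)/(m_iT_D)\in I\}.
\]
By \eqref{eq:osc}, both $Q(v)/(NQ^*(v))$ and $\sqrt{|D|}/(N\sigma)$ lie in $[1-\eta,1+\eta]$. Also $\frac12\log|D|=(1+o(1))y^2$. The class number formula \eqref{eq:cnf} therefore gives, for large $N$,
\[
 \frac{Q(v)}{T_D}=\theta\,\frac{\rho(v)}{y^2},\qquad\text{where }|\theta-1|\le4\eta.
\]
Consequently $\nu_{C\fa_i}(I_{ij})=Z_{ij}$, unless
\[
 Z_i\big([(1-5\eta)\lambda,(1+5\eta)\lambda]\big)\ge1
\]
for some positive endpoint $\lambda$ of $I_{ij}$. By \eqref{eq:first}, this happens for a proportion $O(\eta)$ of the cell, once $z$ and $N$ are large.

Thus \eqref{eq:frozen} shows that the sum of $\Phi$ over the primitive forms of a cell is at most $O(\eta)$ times the size of the cell, apart from $O(1)$ for each form that is not good. The cells contain $O(N^3)$ forms in all. Adding the forms discarded in Step 1, we obtain the bound $O(\eta N^3)$.
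\end{proof}

We now separate the discriminants.

\begin{lemma}\label{lem:single}
Under the hypotheses of Lemma \ref{lem:pooled},
\[
 \sum_{\substack{|D|\le X\\ D\equiv\Delta\bmod M}}|\E_C\Phi(C)|^2=o(X).
\]
\end{lemma}

\begin{proof}
Fix a set $\mathcal P$ of $n$ primes not dividing $M$, and let $M'=M\prod_{q\in\mathcal P}q$. For each class $\Delta'\bmod M'$ lying above $\Delta\bmod M$, let $\mathcal S$ be the set of $q\in\mathcal P$ for which $\Delta'$ is a nonzero square modulo $q$. As $\Delta'$ varies, the events $q\in\mathcal S$ are independent, and each has probability $(q-1)/(2q)\ge1/3$. By Chebyshev's inequality, the proportion of $\Delta'$ with $\#\mathcal S<n/4$ is at most $36/n$.

Suppose that $\#\mathcal S\ge n/4$. For $q\in\mathcal S$ choose $\gamma_q$ with $\gamma_q^2\equiv\Delta'\bmod4q$. For $D\equiv\Delta'\bmod M'$ put $\fq_q=\fa(q,\gamma_q)$. Multiplication by $\fq_q$ permutes $\Cl(D)$, so
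\[
 \E_C\Phi(C)=\E_C\frac1{\#\mathcal S}\sum_{q\in\mathcal S}\Phi(C\fq_q).
\]
By Cauchy--Schwarz,
\begin{equation}\label{eq:vdc}
 |\E_C\Phi(C)|^2\le\frac4n+\frac1{(\#\mathcal S)^2}\sum_{\substack{q,q'\in\mathcal S\\ q\ne q'}}\E_C\,\Phi(C\fq_q)\Phi(C\fq_{q'}).
\end{equation}

We have $\fa(m_i,\beta_i)\fq_q=\fa(m_iq,\beta)$, where $\beta\equiv\beta_i\bmod2m_i$ and $\beta\equiv\gamma_q\bmod2q$. The $2s$ norms $m_iq$ and $m_iq'$ are distinct and squarefree. Hence $\Phi(C\fq_q)\Phi(C\fq_{q'})$ is a function of the kind treated in Lemma \ref{lem:pooled}, with $2s,M',\Delta'$ in place of $s,M,\Delta$.

Multiply \eqref{eq:vdc} by $h(D)$ and sum over $D\equiv\Delta'\bmod M'$ with $|D|\le X$. By Lemma \ref{lem:pooled}, each pair $(q,q')$ contributes $o(X^{3/2})$. Now sum over $\Delta'$, using Lemma \ref{lem:L} (a) for the term $4/n$ and for the classes with $\#\mathcal S<n/4$. This gives
\[
 \limsup_{X\to\infty}X^{-3/2}\sum_{\substack{|D|\le X\\ D\equiv\Delta\bmod M}}h(D)\,|\E_C\Phi(C)|^2\ll n^{-1/2}.
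\]
Let $n\to\infty$ and apply Lemma \ref{lem:L} (c).
\end{proof}

\begin{lemma}\label{lem:fourier}
For every pattern $E$,
\[
 \sum_{|D|\le X}\max_\xi|\E_C\,\varphi_E(C)\xi(C)|^2=o(X),
\]
where $\xi$ runs over all characters of $\Cl(D)$.
\end{lemma}

\begin{proof}
Use the notation of the last proof, with $M=4$ and $\Delta\in\{0,1\}$. For each $q\in\mathcal S$,
\[
 \E_C\,\varphi_E(C)\xi(C)=\E_C\,\xi(C)\xi(\fq_q)\varphi_E(C\fq_q).
\]
Suppose that $\#\mathcal S\ge n/4$. Averaging over $q$ and applying Cauchy--Schwarz, we get
\[
 |\E_C\,\varphi_E(C)\xi(C)|^2\le\frac4n+\frac1{(\#\mathcal S)^2}\sum_{q\ne q'}\big|\E_C\,\varphi_E(C\fq_q)\varphi_E(C\fq_{q'})\big|.
\]
The right side does not depend on $\xi$. By Lemma \ref{lem:single} with $s=2$, each term in the last sum has mean value zero over $D\equiv\Delta'\bmod M'$. The discriminants with $\#\mathcal S<n/4$ have density $O(1/n)$. So the sum in the lemma is $O(X/n)+o(X)$, and $n$ is arbitrary.
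\end{proof}

\begin{proof}[Deduction of Theorems \ref{thm:main} and \ref{thm:group}]
Consider first only patterns with rational endpoints. Lemmas \ref{lem:single} and \ref{lem:fourier} then provide countably many functions $F_1,F_2,\dots$ of $D$, with values in $[0,1]$ and with mean value zero. (We extend each by zero outside its residue class.) The function $\sum_l2^{-l}F_l$ also has mean value zero, so it tends to zero along a set $\mathcal D$ of relative density one. Every $F_l$ tends to zero along $\mathcal D$.

The trivial character in Lemma \ref{lem:fourier} gives Theorem \ref{thm:main} (b), and the other characters give the estimate in Theorem \ref{thm:group} (b). The assertion about cosets follows on expanding the indicator function of a coset in characters.

For Theorem \ref{thm:group} (a), each $\fa_i$ has the form $\fa(m_i,\beta_i)$. There are finitely many choices for $\beta_i\bmod2m_i$ and for $D\bmod4m_1\cdots m_s$. Expand $\prod_i\big(\varpi(E_i)+\varphi_{E_i}(C\fa_i)\big)$. By Lemma \ref{lem:single}, every term except $\prod_i\varpi(E_i)$ has an average over $C$ that tends to zero along $\mathcal D$.

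To allow real endpoints, enclose each endpoint in a rational interval $I$ of length at most $\varepsilon$. The proportion of classes with $\nu_C(I)\ge1$ tends to $1-e^{-|I|}\le\varepsilon$. Moving the endpoints to rationals in these intervals therefore changes the pattern of only $O(\varepsilon h(D))$ classes. Letting $\varepsilon\to0$ proves the general case.

Finally, Theorem \ref{thm:main} (a) follows from (b), since $p(C)>\lambda T_D$ exactly when $\nu_C((0,\lambda])=0$.
\end{proof}

\begin{proof}[Deduction of Corollary \ref{cor:prod}]
Let $S$ be the set of classes with $p(C)\le\lambda T_D$. Each of them contains an invertible ideal of prime norm at most $\lambda T_D$. The density $\tau$ of $S$ tends to $1-e^{-\lambda}$. If $\lambda>\log2$, then eventually $\tau>1/2$, so $S$ meets $CS^{-1}$ for every $C$.

In general, let $f(\xi)=\E_C\one_S(C)\overline{\xi(C)}$. By Theorem \ref{thm:group} (b), $\max_{\xi\ne1}|f(\xi)|=o(1)$, and by Parseval's identity $\sum_\xi|f(\xi)|^2=\tau$. The number of ways to write $C$ as a product of three elements of $S$ is therefore
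\[
 h(D)^2\sum_\xi f(\xi)^3\xi(C)=h(D)^2\big(\tau^3+o(1)\big)>0.\qedhere
\]
\end{proof}

\section{Preliminaries}\label{sec:prelim}

We recall some standard facts about ideals; see \cite[Section 7]{Cox}. Let $Q=(a,b,c)$ be a primitive positive form of discriminant $D$. Then
\[
 \fa_Q=\Z a+\Z\frac{b+\sqrt D}2
\]
is an invertible ideal of norm $a$, and in this basis its norm form $\Nm(\cdot)/a$ is $Q$. The map $Q\mapsto[\fa_Q]$ is a bijection from primitive reduced forms to $\Cl(D)$.

If $m$ is squarefree and prime to $D$, the ideals of norm $m$ are the $\fa(m,\beta)$ with $\beta^2\equiv D\bmod4m$. They are invertible and depend only on $\beta\bmod2m$. For coprime $m$ and $m'$ we have $\fa(m,\beta)\fa(m',\beta)=\fa(mm',\beta)$.

\begin{lemma}\label{lem:ideal}
With $Q$, $m$ and $\beta$ as above, let
\[
 \Gamma=m\Z^2+\begin{pmatrix}(\beta-b)/2&-c\\ a&(\beta+b)/2\end{pmatrix}\Z^2.
\]
Then $\Gamma$ has index $m$ in $\Z^2$, and depends only on $m$, $\beta$ and $Q\bmod2m$. The restriction of $Q/m$ to $\Gamma$ is a primitive integral form of discriminant $D$, and it is the norm form of the class of $\fa_Q\fa(m,\beta)$.
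\end{lemma}

\begin{proof}
Identify $\fa_Q$ with $\Z^2$ by means of its given basis. The displayed matrix is that of multiplication by $(\beta+\sqrt D)/2$, so $\Gamma$ is the ideal $\fa_Q\fa(m,\beta)$. This ideal is invertible and has norm $am$. Its index in $\fa_Q$ is therefore $m$, and its norm form is $\Nm(\cdot)/(am)=Q/m$. The matrix modulo $m$ is determined by $\beta$ and $Q\bmod2m$.
\end{proof}

For every discriminant $D<-4$, fundamental or not, Dirichlet's class number formula reads
\begin{equation}\label{eq:cnf}
 h(D)=\frac{\sqrt{|D|}}\pi L(1,\chi_D).
\end{equation}
The next lemma is classical (compare \cite{CE}), and we include the short proof.

\begin{lemma}\label{lem:L}
\textup{(a)} For any set $\mathcal E$ of discriminants in $[-X,0)$, we have $\sum_{D\in\mathcal E}h(D)\ll X(\#\mathcal E)^{1/2}$.

\textup{(b)} For each $\eta>0$, the upper density of the set of $D$ with $|L(1,\chi_D)/L_z(D)-1|>\eta$ tends to zero as $z\to\infty$.

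\textup{(c)} If $0\le F(D)\le1$ and $\sum_{|D|\le X}h(D)F(D)=o(X^{3/2})$, then $\sum_{|D|\le X}F(D)=o(X)$.
\end{lemma}

\begin{proof}
Fix $z\ge1$ and let $Y=X^{3/4}$. By the P\'olya--Vinogradov inequality, uniformly for $|D|\le X$,
\[
 L(1,\chi_D)-L_z(D)=\sideset{}{'}\sum_{n\le Y}\frac{\chi_D(n)}n+o(1),
\]
where $n$ is restricted to have a prime factor exceeding $z$. Square this sum and add over $D$. If $nn'$ is not a square, the same inequality gives $\sum_{|D|\le X}\chi_D(nn')\ll\sqrt{nn'}\log X$. Such pairs contribute $O(Y\log X)$ in total. If $nn'=w^2$, then $w>z$, and $w^2$ has $O(w^{1/2})$ divisors. Such pairs contribute $O(Xz^{-1/2})$. Thus
\begin{equation}\label{eq:msq}
 \sum_{|D|\le X}|L(1,\chi_D)-L_z(D)|^2\ll Xz^{-1/2}+o(X).
\end{equation}

Taking $z=1$ and using \eqref{eq:cnf}, we get $\sum_{|D|\le X}h(D)^2\ll X^2$, and (a) follows by Cauchy--Schwarz. Part (b) follows from \eqref{eq:msq} and the bound $L_z(D)\gg1/\log z$. For (c), let $\varepsilon>0$. By (b) and \eqref{eq:cnf}, we have $h(D)\gg_\varepsilon\sqrt X$ for all but $\varepsilon X$ of the discriminants with $|D|\le X$, once $X$ is large. This proves (c).
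\end{proof}

Our one deep input is the following special case of the main theorem of Bienvenu \cite{Bie}. For bounded coefficients it is due to Green, Tao and Ziegler \cite{GT1,GT2,GTZ}.

\begin{theorem}\label{thm:lin}
Fix integers $d,k\ge1$ and constants $B,c>0$. Let $\psi_1,\dots,\psi_k:\Z^d\to\Z$ be affine-linear forms whose linear parts are nonzero and pairwise linearly independent, and whose coefficients are at most $(\log N)^B$ in absolute value. Let $K\subseteq[-N,N]^d$ be a convex body of volume at least $cN^d$ on which every $\psi_l$ is positive. Suppose that
\[
 \delta(p)=p^{-d}\#\{t\bmod p:p\nmid\psi_1(t)\cdots\psi_k(t)\}
\]
is positive for every $p$. Then, as $N\to\infty$, uniformly in the forms and in $K$,
\[
 \sum_{t\in K\cap\Z^d}\prod_{l=1}^k\Lambda(\psi_l(t))=(1+o(1))\operatorname{vol}(K)\prod_p\frac{\delta(p)}{(1-1/p)^k},
\]
where $\Lambda$ is the von Mangoldt function.
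\end{theorem}

\section{Proof of Proposition \ref{prop:ss}}

We begin with the small primes, where sums over complete residue systems can be evaluated exactly.

\begin{lemma}\label{lem:complete}
Let $Q_1$ be a primitive form of discriminant $D$. Then
\[
 \frac1{P(z)^2}\#\{u\bmod P(z):(Q_1(u),P(z))=1\}=\frac{V(z)}{L_z(D)}.
\]
\end{lemma}

\begin{proof}
For every $p$, including $p=2$, the form $Q_1$ has exactly $1+\chi_D(p)$ zeros on the projective line over $\Z/p\Z$. It is therefore nonzero at $(p-1)(p-\chi_D(p))$ of the $p^2$ vectors modulo $p$. Now apply the Chinese remainder theorem.
\end{proof}

For a tuple $\bv$ of pairwise nonparallel primitive vectors, let
\[
 \det(\bv)=\prod_{i<j}|\det(v_i,v_j)|.
\]
For $p>z$ put $\epsilon_{\bv}(p)=\delta_{\bv}(p)(1-1/p)^{-k}-1$. Let $\mathcal N$ be the set of squarefree integers with no prime factor $p\le z$, and put $\epsilon_{\bv}(d)=\prod_{p\mid d}\epsilon_{\bv}(p)$ for $d\in\mathcal N$. In what follows, $A$ denotes a positive constant that depends only on $k$ and may change from one occurrence to the next.

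\begin{lemma}\label{lem:eps}
For $d\in\mathcal N$,
\[
 |\epsilon_{\bv}(d)|\le A^{\omega(d)}\frac{(\det(\bv),d)}{d^2}.
\]
In particular, the product and the series
\[
 \fS_{>z}(\bv):=\prod_{p>z}\big(1+\epsilon_{\bv}(p)\big)=\sum_{d\in\mathcal N}\epsilon_{\bv}(d)
\]
converge absolutely.
\end{lemma}

\begin{proof}
Since $v_i$ is primitive, $Q\mapsto Q(v_i)$ is a nonzero linear functional modulo $p$. Hence $1-k/p\le\delta_{\bv}(p)\le1$, and $\epsilon_{\bv}(p)\ll_k1/p$. If $p\nmid\det(\bv)$, then the $v_i$ are distinct points of the projective line modulo $p$, and these functionals are pairwise independent. Inclusion--exclusion then gives $\delta_{\bv}(p)=1-k/p+O_k(p^{-2})$, so that $\epsilon_{\bv}(p)\ll_kp^{-2}$.
\end{proof}

The next lemma adapts the lattice point argument of \cite[Section 6]{FKR}, with determinants of vectors in place of differences of integers.

\begin{lemma}\label{lem:tail}
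For $H\ge2$,
\[
 \sum_{\bv}|\fS_{>z}(\bv)-1|\ll_k\frac{H^{2k}}z+H^{2k-1}(\log H)^A,
\]
where the sum is over $k$-tuples of pairwise nonparallel primitive vectors of length at most $H$.
\end{lemma}

\begin{proof}
Let $g$ be squarefree. We first show that
\begin{equation}\label{eq:count}
 \#\{\bv:g\mid\det(\bv)\}\ll_kk^{2\omega(g)}\Big(\frac{H^{2k}}g+H^{2k-1}\Big).
\end{equation}
If $g\mid\det(\bv)$, we can write $g=\prod_{i<j}g_{ij}$ with $g_{ij}\mid\det(v_i,v_j)$. There are at most $k^{2\omega(g)}$ factorizations to consider. Fix one, and put $g_j=\prod_{i<j}g_{ij}$.

Given the primitive vectors $v_1,\dots,v_{j-1}$, the divisibility conditions confine $v_j$ to a sublattice of $\Z^2$ of index $g_j$. Such a lattice has $O(H^2/g_j+H)$ points of length at most $H$. Multiplying over $j$ gives \eqref{eq:count}. Note also that the count is zero if $g$ has a prime factor greater than $H^2$.

Now $(\det(\bv),d)$ is at most the sum of all $g$ dividing both $d$ and $\det(\bv)$. By Lemma \ref{lem:eps} and \eqref{eq:count}, the sum in the lemma is therefore
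\[
 \ll_kH^{2k}\sum_{\substack{d\in\mathcal N\\ d>1}}\frac{A^{\omega(d)}}{d^2}
 +H^{2k-1}\sum_{d\in\mathcal N}\frac{A^{\omega(d)}}{d^2}\sum_{\substack{g\mid d\\ p\mid g\,\Rightarrow\,p\le H^2}}g.
\]
The first sum over $d$ equals $\prod_{p>z}(1+A/p^2)-1$, which is $O_k(1/z)$. The second is at most
\[
 \prod_p\Big(1+\frac A{p^2}\Big)\prod_{p\le H^2}\Big(1+\frac Ap\Big)\ll_k(\log H)^A.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ss}]
For $v\in\Gamma_i$, let $w_i(v)=1$ if $v$ is primitive in $\Z^2$ and $Q_0(v)/m_i$ is prime to $P(z)$. Let $w_i(v)=0$ otherwise. For the tuples in the starred sum,
\[
 \fS(\bv)=V(z)^{-k}\,w_1(v_1)\cdots w_k(v_k)\,\fS_{>z}(\bv).
\]
By Lemma \ref{lem:tail} with $H=Ry$, replacing $\fS_{>z}(\bv)$ by $1$ changes the sum by
\[
 y^{2k}\Big(O_k\big(R^{2k}(\log z)^k/z\big)+o(1)\Big).
\]
We may then allow repeated vectors, at a cost of $o(y^{2k})$. What remains is the product
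\begin{equation}\label{eq:prod}
 \prod_{i=1}^k\bigg(V(z)^{-1}\sum_{v\in\Gamma_i\cap y\mathcal A_i}w_i(v)\bigg).
\end{equation}

Choose a basis of $\Gamma_i$, and let $u\in\Z^2$ be the coordinate vector of $v$. Then $Q_0(v)/m_i=Q_1(u)$, where $Q_1$ is a primitive form of discriminant $D_0$. By Lemma \ref{lem:complete}, the condition $(Q_1(u),P(z))=1$ selects a proportion $V(z)/L_z(D_0)$ of the residue classes modulo $P(z)$.

This condition already prevents a prime $p\le z$ from dividing $v$. Indeed, $p\mid v$ would give $p^2\mid Q_0(v)$, and hence $p\mid Q_0(v)/m_i$, because $m_i$ is squarefree. A prime $p>z$ divides $v$ if and only if it divides $u$. For any fixed $z'>z$, we remove the multiples of the primes in $(z,z']$ by inclusion--exclusion. The primes beyond $z'$ divide only $O(R^2y^2/z')$ of the vectors.

Count lattice points of $y\mathcal A_i$ in each residue class, and let $y\to\infty$ and then $z'\to\infty$. This gives
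\[
 \sum_{v\in\Gamma_i\cap y\mathcal A_i}w_i(v)
 =y^2\bigg(\frac{\area(\mathcal A_i)}{m_i}\cdot\frac{V(z)}{L_z(D_0)}\prod_{p>z}\Big(1-\frac1{p^2}\Big)+o(1)\bigg).
\]
The product over $p>z$ is $1+O(1/z)$, and $\area(\mathcal A_i)/L_z(D_0)\ll R^2\log z$. Substituting in \eqref{eq:prod} proves the proposition.
\end{proof}

\end{document}
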